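\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\caA}{\mathcal A}
\newcommand{\caB}{\mathcal B}
\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\newcommand{\caF}{\mathcal F}
\newcommand{\caH}{\mathcal H}
\newcommand{\caI}{\mathcal I}
\newcommand{\caK}{\mathcal K}
\newcommand{\caL}{\mathcal L}
\newcommand{\caM}{\mathcal M}
\newcommand{\caN}{\mathcal N}
\newcommand{\caV}{\mathcal V}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fW}{\mathfrak W}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
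\newcommand{\sr}{\mathsf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\pO}{|\Omega\rangle\langle\Omega|}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}

\title{Gapped Hamiltonians on quantum spin chains with fusion category symmetry and their classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the gapped phases of quantum chains whose symmetry is an arbitrary unitary fusion category. The symmetry may be non-invertible, anomalous or spontaneously broken. We assume neither frustration-freeness nor a matrix product form. We show that a translation invariant gapped ground state of a finite range symmetric interaction determines an indecomposable module category together with an autoequivalence of it. If the one-site space may be enlarged, this pair is a complete invariant for gapped paths of translation invariant finite range symmetric interactions. If instead the unit cell may be enlarged, the module category alone is a complete invariant. All values occur. As corollaries, we obtain the classification of chains with a possibly broken finite group symmetry, and the classification of gapped edges of Levin--Wen models by Lagrangian algebras.
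\end{abstract}

\section{Introduction}

In \cite{O3}, Ogata proved that the translation invariant, frustration-free, gapped spin chains with a unique bulk ground state and bounded local degeneracy form a single bulk phase. The connecting paths have finite range and keep the translation invariance. The problem behind this theorem is to list all gapped phases in one dimension.

The list becomes nontrivial when the paths have to respect a symmetry. A finite internal symmetry of a chain is in general not a group, but a unitary fusion category. This notion covers on-site and anomalous group actions, matrix product operator symmetries, and the topological symmetries of anyon chains. The expected answer is that the gapped phases, including those which break the symmetry, correspond one-to-one to the indecomposable module categories \cite{TW,BBPS}. On the edge of a two-dimensional system, the same statement is the prediction that gapped boundaries of a Levin--Wen model are classified by Lagrangian algebras \cite{KK}.

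For on-site groups, the classification was derived for matrix product states (MPS) in \cite{CGW,SPC}. For unbroken groups it has been extended to split and to short-range entangled states \cite{O21,KSY}, and De Roeck, Fraas and Carvalho proved that gapped ground states of ordinary spin chains are short-range entangled \cite{DFC}. For fusion categories, the two closest results are the following. Garre-Rubio, Lootens and Moln\'ar \cite{GLM} established the classification for exact MPS and their parent Hamiltonians. Evans and Jones \cite{EJ} built an infinite volume framework and attached a module category to the states which they call topological. This is a condition on superselection sectors, and no Hamiltonian enters it. To our knowledge, it was not known that a spectral gap produces a module category, nor that two gapped Hamiltonians with the same module category can be connected.

In this paper we prove both statements, with paths of finite range. We also determine what is added when, as in \cite{O3}, the path may not break the translation invariance: there is exactly one further invariant, an autoequivalence of the module category.

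Throughout, $\caC$ is a fixed unitary fusion category, which we take to be strict. Its unit is $\one$, and we write $YZ$ for $Y\otimes Z$. We refer to \cite{EGNO} for tensor categories and to \cite{BR} for ground states. Intervals are subsets of $\bbZ$, and $I^{+r}$ is the $r$-neighborhood of $I$. For a state $\omega$ we set $\|A\|_\omega=\omega(A^*A)^{1/2}$.

\subsection{Fusion spin chains and bulk equivalence}

We call an object $X\in\caC$ \emph{generating} if some power $X^{r_X}$ contains every simple object. By Frobenius reciprocity, $YX^n$ then contains every simple object whenever $Y\ne0$ and $n\ge r_X$. The \emph{fusion spin chain} $\caA=\caA(X)$ \cite{Jo} is the $C^*$-inductive limit of the algebras $\caA_I=\End(X^{|I|})$ over finite intervals $I$. We denote their union by $\caA^{\rm loc}$ and the translations by $\tau_x$.

This is the algebra of symmetric observables. For example, if $\caC={\rm Rep}(G)$, it is the $G$-invariant part of the spin chain with one-site space $X$. In general $\caC$ is Morita dual to the category of symmetry operators \cite{EJ}, so the module categories of the two are in bijection.

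A self-adjoint $h\in\caA^{\rm loc}$ defines the Hamiltonian $\sum_x\tau_x(h)$. We set $\delta_h(A)=\sum_x[\tau_x(h),A]$.

\begin{defn}
A \emph{gapped system} on a generating object $X$ is a pair $(h,\omega)$ of a self-adjoint $h\in\caA^{\rm loc}$ and a translation invariant state $\omega$ on $\caA$ such that, for some $\gamma>0$,
\begin{equation}\label{eq:gap}
\omega(A^*\delta_h(A))\ge\gamma\left(\omega(A^*A)-|\omega(A)|^2\right),\qquad A\in\caA^{\rm loc}.
\end{equation}
\end{defn}

Inequality \eqref{eq:gap} says that $\omega$ is a ground state whose GNS Hamiltonian has a one-dimensional kernel and a gap of at least $\gamma$. Such a state is pure, because the commutant of the GNS representation preserves this kernel. Only symmetric observables are tested. Hence a translation invariant gapped vacuum of a symmetric Hamiltonian restricts to a gapped system, whether or not it breaks the symmetry.

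\begin{defn}
Two gapped systems on $X$ are \emph{bulk equivalent}, $(h_0,\omega_0)\simeq_B(h_1,\omega_1)$, if they are the endpoints of a family of gapped systems $(h_s,\omega_s)$, $s\in[0,1]$, with the following properties.
\begin{enumerate}
\item All $h_s$ lie in one $\caA_I$, the map $s\mapsto h_s$ is continuous, and $s\mapsto\omega_s$ is weak$^*$ continuous.
\item The constant $\gamma$ in \eqref{eq:gap} is independent of $s$.
\end{enumerate}
\end{defn}

If each $h_s$ has only one translation invariant ground state, then the continuity of $\omega_s$ is automatic by compactness, and this is a relation between Hamiltonians.

We use two standard modifications of the chain, one at a time.

\begin{defn}\label{def:enl}
Let $(h,\omega)$ be a gapped system on $X$.
\begin{enumerate}
\item Let $j:X\to\tilde X$ be an isometry and $j_I=j^{\otimes|I|}$. The \emph{enlargement} $(h^j,\omega^j)$ is the system on $\tilde X$ given by
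\[
\omega^j(A)=\omega(j_I^*Aj_I)\quad(A\in\caA(\tilde X)_I),\qquad h^j=j_{I_0}hj_{I_0}^*+J(1-jj^*).
\]
Here $h\in\caA_{I_0}$, and $J$ is so large that the system is gapped (Corollary \ref{cor:enl}). By linear interpolation, its $\simeq_B$-class does not depend on $I_0$ and $J$.
\item The \emph{$L$-blocking} is the gapped system $(\sum_{x=0}^{L-1}\tau_x(h),\omega)$ on $X^L$. A \emph{periodic gapped system} on $X$ is a gapped system on some power of $X$.
\end{enumerate}
\end{defn}

Finally, a \emph{flow} is an automorphism of $\caA$ generated in unit time by a translation invariant, time dependent interaction in $\caA$ which decays faster than any power (Appendix \ref{app}). We write $\omega\sim\omega'$ if $\omega'=\omega\circ\alpha$ for a flow $\alpha$.

\subsection{The classification}

All module categories below are right $\caC$-module categories which are unitary and semisimple, with finitely many simple objects. Unitarity does not change their classification \cite{CGGH,Re}.

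\begin{defn}
A \emph{label} is a class of pairs $(\caM,F)$, where $\caM$ is an indecomposable module category and $F$ is a module autoequivalence of $\caM$. Two pairs give the same label if there is a module equivalence $G:\caM\to\caM'$ with $GF\cong F'G$ as module functors.
\end{defn}

There are only finitely many labels \cite{EGNO}. In Section \ref{sec:inv} we associate with each gapped system a label $\Ind(\omega)=[\caM_\omega,F_\omega]$, which depends only on the state.

\begin{thm}\label{thm:ti}
Let $(h_0,\omega_0)$ and $(h_1,\omega_1)$ be gapped systems on generating objects $X_0$ and $X_1$. The following are equivalent.
\begin{enumerate}
\item There are isometries $j_i:X_i\to\tilde X$ such that $(h_0^{j_0},\omega_0^{j_0})\simeq_B(h_1^{j_1},\omega_1^{j_1})$.
\item There are isometries $j_i:X_i\to\tilde X$ such that $\omega_0^{j_0}\sim\omega_1^{j_1}$.
\item $\Ind(\omega_0)=\Ind(\omega_1)$.
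\end{enumerate}
The path in 1.\ can be chosen so that each Hamiltonian in its interior has exactly one translation invariant ground state. Every label is realized by a nearest neighbor commuting projector Hamiltonian.
\end{thm}

\begin{thm}\label{thm:per}
Let $X$ be generating, with $\dim X>1$. Two periodic gapped systems $(h_0,\omega_0)$, $(h_1,\omega_1)$ on $X$ have bulk equivalent blockings if and only if $\caM_{\omega_0}$ and $\caM_{\omega_1}$ are equivalent module categories. Every indecomposable module category occurs.
\end{thm}

No ancilla is used in Theorem \ref{thm:per}. We call its equivalence classes the \emph{periodic phases}. The paths which we construct also keep a gap for charged excitations, if the endpoints have one (Remark \ref{rem:charged}). We do not address whether enlargement and blocking can be avoided at the same time, as they are in \cite{O3} for frustration-free chains without symmetry.

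For an unbroken group, $F_\omega$ is the charge per site of \cite{CGW}. For a N\'eel state, it is the symmetry operation which undoes a translation. Autoequivalences of module categories have also appeared in the study of pumps \cite{IO,LDM}.

\begin{cor}
Let a finite group $G$ act unitarily on $\bbC^n$, $n\ge2$, so that only the identity acts as a scalar. The periodic phases of $G$-invariant finite range interactions on $\bigotimes_\bbZ{\rm M}_n$ are in bijection with the conjugacy classes of pairs $(K,\psi)$, where $K\subset G$ is a subgroup and $\psi\in H^2(K,U(1))$.
\end{cor}

Indeed, such a representation is generating, and these pairs classify the indecomposable module categories over ${\rm Rep}(G)$ \cite{Os}.

By \cite{JNPW}, the local operators along a straight edge of the Levin--Wen model of $\caC$, compressed to the bulk ground space, form the chain $\caA(X)$ where $X$ is the sum of all simple objects. So a periodic gapped system on this $X$ is a gapped edge of the unperturbed bulk. Indecomposable module categories correspond to Lagrangian algebras in the center \cite{DMNO}, and we obtain the following.

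\begin{cor}
The periodic phases of gapped edges of the Levin--Wen model of a nontrivial $\caC$ are in bijection with the isomorphism classes of Lagrangian algebras in the Drinfeld center $Z(\caC)$.
\end{cor}

Let us describe the proof and the ideas which it borrows. In Section \ref{sec:gs} we fold the fusion chain into an ordinary spin chain, to which we apply a theorem of \cite{DFC} based on Hastings' area law \cite{Ha}. In Section \ref{sec:inv} we deduce that the half-infinite chain is an object of a semisimple module category. This leads to an MPS form with infinite bond dimension, as in Matsui's work on ordinary chains \cite{Ma}. Section \ref{sec:newton} contains the main analytic step. It is a Newton iteration which shows that a gapped state close to a commuting projector ground state can be carried to it \emph{exactly}. The threshold does not depend on the length scale or on the local dimension, so one qualitative approximation suffices. In Section \ref{sec:red} we obtain this approximation from the block unitaries of MPS renormalization \cite{VC,SPC}. To keep the translation invariance, we apply them on a superposition of random partitions, similar to the markers of ergodic theory \cite{KS}. Section \ref{sec:path} turns flows into gapped paths of finite range, by the method of \cite{BHM,BMNS,NSY2}.

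\section{Gapped ground states on fusion spin chains}\label{sec:gs}

In this section we derive the consequences of the gap which we need later. We denote GNS vectors by $\Omega$ and omit the symbol for the representation.

\subsection{Local surgery}

If $Z$ contains every simple object, then for every $Y$ there are finitely many morphisms
\begin{equation}\label{eq:kraus}
a_i:Y\to Z\quad\text{with}\quad\textstyle\sum_ia_i^*a_i=1_Y .
\end{equation}
This replaces the resetting of spins on an ordinary chain.

\begin{lem}\label{lem:energy}
Let $\omega$ be a translation invariant ground state of a self-adjoint $h\in\caA^{\rm loc}$. Then $\omega(h)\le\varphi(h)$ for every translation invariant state $\varphi$.
\end{lem}
\begin{proof}
Let $H_n$ be the sum of the terms supported in $[1,n]$, and $e$ its lowest spectral projection. The range of $e\otimes1_{X^{r_X}}$ contains every simple object. So there are $K_i=eK_i\in\caA_{[1,n+r_X]}$ with $\sum K_i^*K_i=1$. Then
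\[
0\le\sum_i\omega(K_i^*\delta_h(K_i))\le\min{\rm spec}(H_n)-\omega(H_n)+O(1)\le\varphi(H_n)-\omega(H_n)+O(1).
\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

In the next lemma the chain may be a fusion chain or an ordinary one, and nothing is assumed to be translation invariant. Let $\hat h_x$ be the terms of a finite range interaction, with $\|\hat h_x\|\le b$, and let $\hat\delta=\sum_x[\hat h_x,\cdot\,]$. Let $e_y$ be commuting projections, supported within a bounded distance of $y$, which commute with all $\hat h_x$. Let $\psi$ be a state with $\psi(e_y)=1$ for all $y$. We say that a local operator $B$ has \emph{type} $S$ if $e_yB\Omega=0$ for $y\in S$ and $e_yB\Omega=B\Omega$ for $y\notin S$.

\begin{lem}\label{lem:penalty}
Assume the following.
\begin{enumerate}
\item[(a)] Inequality \eqref{eq:gap} holds for $\psi$, $\hat\delta$ and all operators of type $\emptyset$.
\item[(b)] For each finite $S$ there are finitely many local $K_i$ with $\sum K_i^*K_i=1$, such that $K_iB$ has type $\emptyset$ whenever $B$ has type $S$. At most $c|S|$ of the $\hat h_x$ fail to commute with all $K_i$.
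\end{enumerate}
Then, for $J\ge\gamma+2bc$, the state $\psi$ satisfies \eqref{eq:gap} for the Hamiltonian $\sum\hat h_x+J\sum(1-e_y)$.
\end{lem}
\begin{proof}
Let $B$ be local. Multiplying it from the left by the joint spectral projections of the finitely many $e_y$ which do not commute with it, we write $B=\sum_SB_S$. Both $B_S$ and $\hat\delta(B_S)$ have type $S$. Different types give orthogonal vectors, so it suffices to treat an operator $B$ of one type $S\ne\emptyset$. By (a) and (b),
\[
0\le\sum_i\psi\big((K_iB)^*\hat\delta(K_iB)\big)\le\psi(B^*\hat\delta(B))+2bc|S|\,\psi(B^*B).
\]
The penalty term contributes $J|S|\psi(B^*B)$, and the claim follows.
\end{proof}

\begin{cor}\label{cor:enl}
In Definition \ref{def:enl}, $(h^j,\omega^j)$ has gap $\gamma$ as soon as $J\ge\gamma+2\|h\|(r_X+1)|I_0|$.
\end{cor}
\begin{proof}
Take $\hat h_x=\tau_x(j_{I_0}hj_{I_0}^*)$ and $e_y=\tau_y(jj^*)$. For $B$ of type $\emptyset$, (a) is \eqref{eq:gap} for $j_I^*Bj_I$ with $I$ large. For (b), let $I$ be a connected component of $\bigcup_{y\in S}[y,y+r_X]$. Apply \eqref{eq:kraus} to $Y=\tilde X^{|I|}$, $Z=X^{|I|}$, and use the operators $j_Ia_i$. Take products over the components.
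\end{proof}

\subsection{Local approximation of excitations}

\begin{defn}[\it Condition T]
Let $\xi\in\bbN$. A state $\omega$ satisfies \emph{Condition T$(\xi)$} if for every finite interval $I$, every $A\in\caA_I$ with $\|A\|\le1$, and every $n\ge1$, there is $T\in\caA_{I^{+n\xi}}$ with
\[
\|T\|\le\|A\|_\omega,\qquad\|A-T\|_\omega\le e^{-n}.
\]
\end{defn}

\begin{lem}\label{lem:T}
If $(h,\omega)$ is a gapped system, then $\omega$ satisfies Condition T$(\xi)$. The number $\xi$ depends only on $\gamma$ and on upper bounds for $\|h\|$ and for the range $R$ of $h$.
\end{lem}
\begin{proof}
Let $l\in\bbN$ and $\caN=\caA_{I^{+lR}}$. Let $c$ be a contraction on the GNS space which commutes with $\caN$, and put $B=A^*A-\omega(A^*A)$. We follow the proof of exponential clustering \cite{HK,NS}. Let $B(t)$ be the time evolution of $B$, and $f(t)=e^{-t^2/2l}/(2\pi it)$. The principal value of $\int f(t)e^{itE}dt$ is $\frac12{\rm erf}(E\sqrt{l/2})$, and $B\Omega$ has energy at least $\gamma$. Since $[c,B]=0$, it follows that
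\[
\Big|\langle\Omega,cB\Omega\rangle-\int f(t)\langle\Omega,[c,B(t)]\Omega\rangle\,dt\Big|\le e^{-\gamma^2l/2}.
\]
We bound the integrand by Lemma \ref{lem:LR} when $|t|$ is less than a small multiple of $l$, and by the Gaussian otherwise. This gives $|\langle\Omega,cB\Omega\rangle|\le Ce^{-l/C}$, with $C$ independent of $I$. In other words, the functionals on $\caN'$ defined by the vectors $A\Omega$ and $\|A\|_\omega\Omega$ differ in norm by at most $Ce^{-l/C}$.

The GNS space has the form $\bigoplus_i\bbC^{n_i}\otimes\caK_i$, with $\caN$ acting as $\bigoplus_i{\rm M}_{n_i}$. Apply Uhlmann's theorem and the Powers--St{\o}rmer inequality in each summand. We get a unitary $u\in\caN$ with $\big\|A\Omega-\|A\|_\omega u\Omega\big\|^2\le Ce^{-l/C}$. Take $T=\|A\|_\omega u$, with $l$ a sufficiently large fixed multiple of $n$.
\end{proof}

\subsection{Folding and the half-infinite chain}

We use the following result on ordinary spin chains. It does not assume translation invariance.

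\begin{thm}[{\cite[Section 3.3]{DFC}}]\label{thm:dfc}
Let $\caB$ be a spin chain with bounded one-site dimensions. Let $\psi$ be a state which satisfies \eqref{eq:gap} for a uniformly bounded finite range interaction. Then there are $C,c>0$ such that, for all $x\in\bbZ$ and $l\in\bbN$, the restriction of $\psi$ to $\caB_{\le x}\otimes\caB_{>x+l}$ differs in norm from $\psi|_{\caB_{\le x}}\otimes\psi|_{\caB_{>x+l}}$ by at most $Ce^{-cl}$.
\end{thm}

\begin{lem}\label{lem:fold}
Let $(h,\omega)$ be a gapped system. For large $l$, the states $A\otimes A'\mapsto\omega(AA')$ and $A\otimes A'\mapsto\omega(A)\omega(A')$ on $\caA_{\le0}\otimes\caA_{>l}$ differ in norm by at most $1$.
\end{lem}
\begin{proof}
Let $\caB$ be the ordinary chain which is trivial at sites $y\le0$, and has the one-site space $\caK=\bigoplus_{a,b}\Hom(b,XaX)$ at sites $y\ge1$. Here $a$ and $b$ run over the simple objects, and we call them the inner and the outer charge. Let $e_y$, $y\ge1$, be the projection on which the inner charge at $y$ equals the outer charge at $y-1$. By convention, the outer charge at $0$ is $\one$. Composition of morphisms gives unitary identifications
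\begin{equation}\label{eq:paths}
\bigoplus_{a,c}\Hom(c,X^{n-k}aX^{n-k})=e_{k+2}\cdots e_n\,\caK^{\otimes(k,n]}.
\end{equation}
In particular, we get isometries $U_n:\bigoplus_c\Hom(c,X^{2n})\to\caK^{\otimes[1,n]}$ with range projection $e_1\cdots e_n$. If $B\in\caB_{[1,n-1]}$, then $\Gamma(B)=U_n^*BU_n$ preserves $c$, so it is an element of $\caA_{(-n,n]}$. It does not depend on $n$. Let $\psi=\omega\circ\Gamma$.

Let $I$ be an interval in $(-n,n]\setminus(-k,k]$. An element $A\in\caA_I$ acts on \eqref{eq:paths} by composition; if $k=0$ we use only $a=\one$. Extending by zero, we obtain a $*$-homomorphism $A\mapsto\hat A\in\caB_{(k,n]}$. The operator $\hat A$ commutes with all $e_y$, and $\hat AU_N=U_NA$ for $N\ge n$. Applying this to $\tau_x(h)$, with $n-k$ minimal, we get a bounded finite range interaction $\hat h_x$ on $\caB$.

We check the assumptions of Lemma \ref{lem:penalty}. We have $\Gamma\circ\hat\delta=\delta_h\circ\Gamma$. If $B$ has type $\emptyset$ and $B'$ is local, then for large $N$
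\[
\psi(B^*B')=\psi(B^*e_1\cdots e_NB')=\omega(\Gamma(B)^*\Gamma(B')).
\]
Hence (a) follows from \eqref{eq:gap}. For (b), let $[u,v]$ be a connected component of $\bigcup_{y\in S}[y,y+r_X]$. Measure the outer charge $a$ at $u-1$ and the inner charge $c$ at $v+1$. Then reset the sites of $[u,v]$ to a unit vector in the nonzero space $\Hom(c,X^{v-u+1}aX^{v-u+1})$. The Kraus operators of the product of these channels satisfy (b).

Thus Theorem \ref{thm:dfc} applies to $\psi$. For $A\in\caA_{(-n,n]}$ and $A'\in\caA_{(n+l,n']}$, the map $A\otimes A'\mapsto\hat A\otimes\hat A'\in\caB_{\le n}\otimes\caB_{>n+l}$ is a $*$-homomorphism, and $\psi(\hat A\hat A')=\omega(AA')$. So the two states of the lemma differ by at most $Ce^{-cl}$ on $\caA_{(-n,n]}\otimes\caA_{(n+l,n']}$. Translate by $-n$, and let $n$ and $n'-n$ tend to infinity.
\end{proof}

\begin{prop}\label{prop:split}
Let $(h,\omega)$ be a gapped system. The von Neumann algebra generated by $\caA_{\le0}$ in the GNS representation of $\omega|_{\caA_{\le0}}$ has a minimal projection.
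\end{prop}
\begin{proof}
Fix $l$ as in Lemma \ref{lem:fold}, and let $\caN$ be the $C^*$-algebra generated by $\caA_{\le0}$ and $\caA_{>l}$. We first show that its commutant $\caN'$ in the GNS representation of $\omega$ is finite dimensional.

Let $\caN_n\subset\caA_{(-n,n]}$ be generated by $\caA_{(-n,0]}$ and $\caA_{(l,n]}$. As an $\caN_n$-module, $\bigoplus_c\Hom(c,X^{2n})$ is a sum of at most $d=\sum_{a,b,c}\dim\Hom(c,aX^lb)$ irreducible modules. Pinch to the isotypic components, and average over the Weyl unitaries of each multiplicity space. This gives a conditional expectation $\mathcal E_n:\caA_{(-n,n]}\to\caN_n$ with $\mathcal E_n(A)\ge d^{-3}A$ for $A\ge0$.

Suppose that $\caN'$ contains $k$ orthogonal nonzero projections. Choose a unit vector in the range of each, and take the discrete Fourier transform of these vectors. We get orthonormal vectors $\eta_1,\dots,\eta_k$ which define the same state $\varphi$ on $\caN$. As $\omega$ is pure, there is a self-adjoint $A$ in some $\caA_{(-n,n]}$ with $\|(A-m)\eta_m\|<1/4$ for $m=1,\dots,k$. Its spectral projections $A_m$ for $(m-\frac12,m+\frac12)$ satisfy
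\[
\tfrac34k\le\sum_m\langle\eta_m,A_m\eta_m\rangle\le d^3\varphi\Big(\mathcal E_n\Big(\sum_mA_m\Big)\Big)\le d^3 .
\]
Hence $\caN'$ is finite dimensional.

So the GNS representation of the first state in Lemma \ref{lem:fold} is a finite sum of irreducible ones. It is not disjoint from that of the second state, which generates a tensor product $M_L\mathbin{\bar\otimes}M_R$ of von Neumann algebras. Therefore $M_L\mathbin{\bar\otimes}M_R$ has a type I factor as a direct summand. This summand is a tensor product of factor summands of $M_L$ and $M_R$, and both of them must be of type I.
\end{proof}

\section{The invariant}\label{sec:inv}

In this section we define $\Ind(\omega)$, show that flows preserve it, and compute it for a family of models.

\subsection{The category of the half-infinite chain}

Let $\fL$ be the $C^*$-category with the same objects as $\caC$, in which $\fL(Y,Z)$ is the completion of $\bigcup_n\Hom(X^nY,X^nZ)$. The inclusions are $a\mapsto1_X\otimes a$. We think of $Y$ as attached to the right end of the half chain $(-\infty,0]$. Thus $\fL(X^N,X^N)=\caA_{\le N}$ for $N\ge0$. The category $\caC$ acts on $\fL$ by tensoring on the right. Reading $X^nY$ as $X^{n-1}(XY)$ gives isomorphisms
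\[
\sigma:\fL(Y,Z)\to\fL(XY,XZ).
\]
They form a module functor, which equals $\tau_1$ on $\caA_{\le N}$.

Let $(h,\omega)$ be a gapped system. Let $\caH^N_Y$ be the Hilbert space obtained from $\fL(X^N,Y)$ with the form $\omega(b^*c)$. We let $a\in\fL(Y,Z)$ act from $\bigoplus_{N,W}\caH^N_{YW}$ to $\bigoplus_{N,W}\caH^N_{ZW}$ by $c\mapsto(a\otimes1_W)c$, where $W$ runs over the objects of $\caC$ up to isomorphism. The $\sigma$-weak closures $\fW(Y,Z)$ form a $W^*$-category $\fW=\fW_\omega$. The predual of $\fW(Y,Z)$ is the closed span of the functionals
\begin{equation}\label{eq:func}
a\mapsto\omega\big(b^*(a\otimes1_W)c\big),\qquad b\in\fL(X^N,ZW),\quad c\in\fL(X^N,YW).
\end{equation}
Hence the action of $\caC$ and the states $\omega|_{\caA_{\le N}}$ extend normally to $\fW$. A functional \eqref{eq:func} with index $N$ is also one with index $N+1$, as we see by tensoring $b$ and $c$ with $1_X$. By translation invariance, $\sigma$ matches the functionals with index $N$ on $\fL(Y,Z)$ with those with index $N+1$ on $\fL(XY,XZ)$. Therefore $\sigma$ extends to normal isomorphisms $\fW(Y,Z)\to\fW(XY,XZ)$.

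We adjoin to $\fW$ the ranges of all projections.

\begin{defn}
We denote by $\caM_\omega$ the full subcategory of the objects of $\fW$ with a finite dimensional endomorphism algebra, and by $F_\omega$ the restriction of $\sigma$ to $\caM_\omega$.
\end{defn}

\begin{prop}\label{prop:atomic}
The pair $(\caM_\omega,F_\omega)$ defines a label, which we denote by $\Ind(\omega)$. Every object of $\fW$ is an orthogonal direct sum of objects of $\caM_\omega$.
\end{prop}
\begin{proof}
The algebra of Proposition \ref{prop:split} is a direct summand of $\fW(\one,\one)$. So there is an object $m$ with $\End(m)=\bbC$. Let $\sr:\one\to\bar YY$ and $\bar\sr:\one\to Y\bar Y$ solve the conjugate equations for $Y\in\caC$. The formula $E(a)=(1_m\otimes\bar\sr^*)(a\otimes1_{\bar Y})(1_m\otimes\bar\sr)$ defines a positive functional on $\End(mY)$. A nonzero projection $e$ can be written as $(1_{mY}\otimes\sr^*)(x\otimes1_Y)$ with $x=(e\otimes1_{\bar Y})(1_m\otimes\bar\sr)$. Hence $E(e)=\|x\|^2\ge\|\sr\|^{-2}$, and $\End(mY)$ is finite dimensional.

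It follows that the objects isomorphic to summands of some $mY$ form an indecomposable semisimple module category $\caM$ with finitely many simple objects. Let $z_Y\in\fW(Y,Y)$ be the supremum of the projections with range in $\caM$. Then $z_Za=az_Y$ for $a\in\fW(Y,Z)$. Moreover $z_{YW}=z_Y\otimes1_W$. Here $\ge$ is clear, and $\le$ holds because, by Frobenius reciprocity, no nonzero object of $\caM$ maps nontrivially into the range of $(1-z_Y)\otimes1_W$.

So the functionals $A\mapsto\omega(z_{X^N}A)$ on $\caA_{\le N}$ are compatible and dominated by $\omega$. As $\omega$ is pure, they equal $t\omega$ for a number $t$. Evaluating the normal extension at $z_{X^N}$ gives $t=t^2$. For the functionals \eqref{eq:func} we find
\[
\omega(b^*(z_Y\otimes1_W)c)=\omega(z_{X^N}b^*c)=t\,\omega(b^*c),
\]
so $z_Y=t1_Y$. Since $z_\one\ne0$, we have $t=1$. This proves the second statement, and $\caM=\caM_\omega$. Finally, $\sigma$ is fully faithful. So it permutes the finitely many classes of simple objects, and $F_\omega$ is an equivalence.
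\end{proof}

\begin{lem}\label{lem:flowinv}
If the states $\omega,\omega'$ of two gapped systems satisfy $\omega\sim\omega'$, then $\Ind(\omega)=\Ind(\omega')$.
\end{lem}
\begin{proof}
Let $\omega'=\omega\circ\alpha$. We split the generator of $\alpha$ into terms supported in intervals, translation covariantly and with rapidly decaying norms. Let $\alpha^-$ be generated by the terms supported in $(-\infty,0]$. The estimates of Appendix \ref{app} also hold when an object is attached at the right end. So $\alpha^-$ acts on every $\fL(Y,Z)$, as a limit of conjugations by unitaries $U\otimes1$ with $U\in\caA_{\le0}$. It is a module automorphism of $\fL$ which fixes the objects.

Let $N\ge0$. The terms which are supported neither in $(-\infty,0]$ nor in $(N,\infty)$ have summable norms. By Lemma \ref{lem:ql}, there is a unitary $u_N\in\caA$ with $\alpha=\Ad u_N\circ\alpha^-$ on $\caA_{\le N}$. Approximating $u_N$ by local elements, we see that each functional \eqref{eq:func} for $\omega'$ is a norm limit of functionals \eqref{eq:func} for $\omega$ composed with $\alpha^-$. The converse holds too, because $\omega\circ\alpha^-=\omega'\circ\Ad(\alpha^{-1}(u_N^*))$ on $\caA_{\le N}$. Thus $\alpha^-$ extends to a module isomorphism $\fW_{\omega'}\to\fW_\omega$.

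The map $\sigma\alpha^-\sigma^{-1}$ on $\fL(XY,XZ)$ is generated by the terms supported in $(-\infty,1]$. So it equals $\Ad(v\otimes1)\circ\alpha^-$ for a unitary $v\in\caA_{\le1}=\fL(X,X)$ independent of $Y$ and $Z$. The family $v\otimes1_Y$ is an isomorphism of module functors $\alpha^-\sigma\cong\sigma\alpha^-$.
\end{proof}

\subsection{Model states}

\begin{notation}\label{nota}
Let $\caM$ be an indecomposable module category. We recall the following facts \cite{Mu,LR,EGNO}. There is a unitary multifusion category
$\left(\begin{smallmatrix}\caD&\caM\\ \bar\caM&\caC\end{smallmatrix}\right)$
in which $d\mapsto d\otimes-$ identifies the fusion category $\caD$ with the module endofunctors of $\caM$. An autoequivalence is thus an invertible object $g\in\caD$, and we also write labels as $[\caM,g]$. The object $g$ has finite order and dimension $1$. For $D\in\caM$ we fix a standard solution $\sr:\one\to\bar DD$, $\bar\sr:\one_\caD\to D\bar D$ of the conjugate equations. Standard solutions define a faithful trace $\Tr$, which is multiplicative under $\otimes$ and can be computed by closing strands on either side. We also allow objects $\bigoplus_m\caL_m\otimes m$ with Hilbert spaces $\caL_m$ as multiplicities. On their endomorphisms the trace is $\sum_m\dim(m)\Tr_{\caL_m}$.
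\end{notation}

The following models are versions, twisted by $g$, of the known fixed point models \cite{In,GLM,EJ}. A \emph{bond} is a pair $(D,\zeta)$ of an object $D\in\caM$ and an isometry $\zeta:\one_\caD\to D\bar D$. Put $X_D=\bar DgD\in\caC$. Let $j:X_D\to X$ be an isometry into a generating object, and set
\[
P=(j\otimes j)(1_{\bar Dg}\otimes\zeta\zeta^*\otimes1_{gD})(j\otimes j)^*\in\caA_{[0,1]},\qquad Q=1-P.
\]
The projections $P_x=\tau_x(P)$ commute. We write $Q_x=1-P_x$, $P_I=\prod_{x\in I}P_x$ and $Q_I=1-P_I$. The projection $P_{[1,n-1]}\in\caA_{[1,n]}$, $n\ge2$, is the range projection of the isometry
\begin{equation}\label{eq:Jn}
\mathsf J_n=j^{\otimes n}\big(1_{\bar Dg}\otimes(\zeta\otimes1_g)^{\otimes(n-1)}\otimes1_D\big):\bar Dg^nD\to X^n .
\end{equation}
If $A\in\caA_{[2,n-1]}$, then $\mathsf J_n^*A\mathsf J_n\in1_{\bar D}\otimes\End(g^n)\otimes1_D$ is a scalar. Therefore there is a state $\nu$ with
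\begin{equation}\label{eq:ltqo}
P_{[x,y]}AP_{[x,y]}=\nu(A)P_{[x,y]},\qquad A\in\caA_{(x,y]} .
\end{equation}
It is the only state with $\nu(P_x)=1$ for all $x$. We call it a \emph{model state} of the bond. For local $A$ and large $I$, \eqref{eq:ltqo} gives
\[
\nu(A^*\delta_Q(A))=\sum_x\nu(A^*Q_xA)\ge\nu(A^*Q_IA)=\nu(A^*A)-|\nu(A)|^2 .
\]
So $(Q,\nu)$ is a gapped system with $\gamma=1$.

\begin{lem}\label{lem:model}
$\Ind(\nu)=[\caM,g]$.
\end{lem}
\begin{proof}
Let $e=\inf_nP_{[-n,-1]}\in\fW_\nu(\one,\one)$. For $f:DY\to DZ$ define
\[
\Theta(f)=(e\otimes1_Z)(j\otimes1_Z)(1_{\bar Dg}\otimes f)(j^*\otimes1_Y),
\]
where the last three factors act on the site $0$ and on the attached object. This is a $*$-functor with $\Theta(1_{DY})=e\otimes1_Y$, and it commutes with the action of $\caC$.

Let $a\in\Hom(X^nY,X^nZ)$. The compression of $1_X\otimes a$ by $\mathsf J_{n+1}$ is $1_{\bar D}$ tensored with a morphism $g^{n+1}DY\to g^{n+1}DZ$. As $g$ is invertible, this morphism has the form $1\otimes f$, and then $(e\otimes1)a(e\otimes1)=\Theta(f)$. Finite dimensional spaces are weakly closed, so $\Theta$ is full.

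Every object of $\caM$ is a summand of some $DY$, so $\Theta$ extends to a module functor $\caM\to\caM_\nu$. If it were not faithful, it would kill a simple object, and then all of the indecomposable $\caM$. This contradicts $\nu(e)=1$. Since $\caM_\nu$ is indecomposable, $\Theta$ is an equivalence.

Finally, let $u=(1_D\otimes j)(\zeta\otimes1_{gD}):gD\to DX$. From $\sigma(e)=(e\otimes1_X)P_0=\Theta(uu^*)$ we get
\[
\sigma(\Theta(f))=\Theta\big((u\otimes1_Z)(1_g\otimes f)(u^*\otimes1_Y)\big).
\]
Hence $\Theta(u)\otimes1_Y$ is an isomorphism of module functors $\Theta(g\otimes-)\cong\sigma\Theta$.
\end{proof}

Two isometries between the same pair of objects differ by a unitary of the target, and a one-site unitary defines a flow. So the $\sim$-class of $\nu$ does not depend on $j$, and the same is true for an enlargement $\omega^j$.

\begin{lem}\label{lem:bonds}
Let $(D_0,\zeta_0)$ and $(D_1,\zeta_1)$ be bonds for $(\caM,g)$. If a generating object $X$ contains $X_{D_0\oplus D_1}$, then their model states on $X$ satisfy $\nu_0\sim\nu_1$.
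\end{lem}
\begin{proof}
Let $D=D_0\oplus D_1$ and fix an isometry $j:X_D\to X$. By the uniqueness after \eqref{eq:ltqo}, the model state of $(D_i,\zeta_i)$ for the restriction of $j$ is the model state of $(D,\zeta_i)$. Choose a self-adjoint $b\in\End(D\bar D)$ with $e^{ib}\zeta_0=\zeta_1$, and put $k=(j\otimes j)(1\otimes b\otimes1)(j\otimes j)^*$. Then $k$ commutes with its translates, and with the projections $P_x$, $x\ne0$, of both bonds. So the flow generated by $k$ maps one family of projections to the other.
\end{proof}

\section{States close to a model state}\label{sec:newton}

In this section we prove the following proposition. The constant in it does not depend on the chain, on $P$, or on $\xi$.

\begin{prop}\label{prop:rigid}
There is a universal $\eps_*>0$ with the following property. Let $P\in\caA_{[0,1]}$ be a projection whose translates commute. Let $\varphi$ be a translation invariant state which satisfies Condition T$(\xi)$ and $\|Q_{(0,\xi]}\|_\varphi\le\eps_*$. Then there is a flow $\alpha$ with $\varphi\circ\alpha(P)=1$.
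\end{prop}

We begin with one step of the iteration. The letter $C$ denotes universal constants.

\begin{lem}\label{lem:step}
Let $\varphi$ be translation invariant and $\|Q_{(0,\xi]}\|_\varphi\le\eps$. Suppose that there are $N\ge1$ and $T\in\caA_{(-N\xi,(N+1)\xi]}$ with
\[
\|T\|\le2\eps,\qquad\|Q_{(0,\xi]}-T\|_\varphi\le\eps^2 .
\]
Then there is a self-adjoint $k$, supported in an interval of length $4N\xi$, with $\|k\|\le4\eps/\xi$ and
\[
\|e^{i\delta_k}(Q_{(0,\xi]})\|_\varphi\le CN^2\eps^2 .
\]
\end{lem}
\begin{proof}
Put $p_a=P_{(a\xi,(a+1)\xi]}$ and $q_a=1-p_a$ for $a\in\bbZ$, and $p_W=\prod_{a\in W}p_a$. Replacing $T$ by $q_0T$, we may assume $T=q_0T$. Let $M=N+1$ and
\[
S=p_{[-M,-1]}T,\qquad T_a=\tau_{a\xi}(T),\qquad S_a=\tau_{a\xi}(S).
\]
Note that $p_b$ commutes with $T_a$ if $|a-b|>M$. We write $A\approx B$ for $\|A-B\|_\varphi\le CN^2\eps^2$, and we repeatedly use $\|BA\|_\varphi\le\|B\|\|A\|_\varphi$.

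Let $I\subset(0,2\xi]$ be an interval of length $\xi$. Put $W=[-2M,M+1]$ and $W'=[-M,M+1]$. Then $Q_Ip_W=0$, and $Q_I$ commutes with $T_a$ and $S_a$ for $a\notin W'$. Since $\|1-p_W\|_\varphi\le CN\eps$, we have $\|q_a-T_ap_W\|_\varphi\le CN\eps^2$. Therefore
\[
Q_I=Q_I(1-p_W)=\sum_{a\in W}Q_Ip_{[-2M,a)}q_a\approx\sum_{a\in W}Q_Ip_{[-2M,a)}T_ap_W .
\]
The terms with $a\notin W'$ vanish, because $Q_I$ can be moved next to $p_W$. In the other terms, the factors $p_b$ with $b<a-M$ can be moved through $T_a$ and absorbed in $p_W$. Hence
\[
Q_I\approx\sum_{a\in W'}Q_IS_ap_W\approx\sum_{a\in W'}Q_IS_a .
\]
We also have $\|S_aQ_I\|_\varphi\le2\eps^2$ and $\|S_a^*Q_I\|_\varphi\le2\eps^2$. As $S_a^*=S_a^*q_a$, we have $\|Q_IS_a^*\|_\varphi\le2\eps^2$ as well. It follows that
\begin{equation}\label{eq:lin}
Q_I\approx\sum_{a\in\bbZ}[Q_I,S_a-S_a^*].
\end{equation}

We translate \eqref{eq:lin} so that $I$ becomes $(0,\xi]$, and average over $\xi$ consecutive choices of $I$. This is allowed because $\varphi$ is translation invariant. With $k=(S-S^*)/(i\xi)$ we obtain
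\[
Q_{(0,\xi]}+i\delta_k(Q_{(0,\xi]})\approx0 .
\]
The element $k$ has the stated support and norm, so $\|\delta_k^2(Q_{(0,\xi]})\|\le CN^2\eps^2$. Taylor's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Put $q=Q_{(0,\xi]}$ and
\[
\eps_n=\eps_*^{(3/2)^n},\qquad N_n=300^n\lceil20\log(1/\eps_*)\rceil .
\]
We choose $\eps_*\le1/4$ so small that $64N_n\le\eps_n^{-1/2}$ and $CN_n^2\le\eps_n^{-1/2}$ for all $n\ge0$, with $C$ from Lemma \ref{lem:step}. We construct self-adjoint elements $k_n$, of range $R_n=4N_n\xi$ and norm at most $4\eps_n/\xi$, such that
\[
\|q\|_{\varphi\circ\beta_n}\le\eps_n,\qquad\beta_n=e^{i\delta_{k_0}}\circ\cdots\circ e^{i\delta_{k_{n-1}}} .
\]
For $n=0$ this is the assumption. Suppose that it holds for $n$.

Let $l<n$. We have $4R_l\|k_l\|\le\eps_l^{1/2}\le1/2$. By Lemma \ref{lem:LR}, $e^{\pm i\delta_{k_l}}$ enlarges supports by at most $8\cdot2^{n-l}R_l$, up to a relative error
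\[
\eps_l^{4\cdot2^{n-l}}=\eps_n^{4(4/3)^{n-l}}\le\eps_n^{4+n-l}.
\]
These errors sum to at most $\eps_n^4$, and the distances sum to at most $d=N_n\xi/4$. Hence, for $A\in\caA_I$, each of $\beta_n^{\pm1}(A)$ is within $\eps_n^4\|A\|$ of an element of $\caA_{I^{+d}}$ of norm $\|A\|$.

Let $A$ be this approximation of $\beta_n(q)$, so that $\|A\|_\varphi\le2\eps_n$. We apply Condition T$(\xi)$ for $\varphi$ to $A$, with the integer $\lceil4\log(1/\eps_n)\rceil\le N_n/4$. We get $T'$ with $\|T'\|\le2\eps_n$ and $\|A-T'\|_\varphi\le\eps_n^4$. Let $T$ be the local approximation of $\beta_n^{-1}(T')$. Then $T$ is supported in $(0,\xi+1]^{+3d}\subset(-N_n\xi,(N_n+1)\xi]$, and
\[
\|T\|\le2\eps_n,\qquad\|q-T\|_{\varphi\circ\beta_n}\le3\eps_n^4\le\eps_n^2 .
\]
Lemma \ref{lem:step}, applied to $\varphi\circ\beta_n$, gives $k_n$ with $\|q\|_{\varphi\circ\beta_{n+1}}\le CN_n^2\eps_n^2\le\eps_{n+1}$. This closes the induction.

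Let $\chi_n$ be a continuous function with $0\le\chi_n\le2^{n+2}$, integral $1$, and support in $[1-2^{-n},1-2^{-n-1}]$. Since $2^nR_n^m\|k_n\|\to0$ for every $m$, the path $k(t)=\sum_n\chi_n(t)k_n$ is continuous on $[0,1]$ in all the norms of Appendix \ref{app}. It generates a flow $\alpha$ with $\alpha(q)=\lim\beta_n(q)$. Hence $\varphi\circ\alpha(q)=0$, and $\varphi\circ\alpha(P)=1$ by translation invariance.
\end{proof}

\section{Reduction to model states}\label{sec:red}

Throughout this section, $(h,\omega)$ is a gapped system on $X$, and $(\caM,g)$ represents $\Ind(\omega)$. We prove the following.

\begin{prop}\label{prop:red}
There is a bond $(D,\zeta)$ for $(\caM,g)$ with the following property. Let $Y$ be an object containing $X$ and $X_D$, and $\tilde X=Y\oplus Y$. Let $j:X\to\tilde X$ be an isometry, and $\nu$ a model state of $(D,\zeta)$ on $\tilde X$. Then for each $\xi$ there is a weak$^*$ neighborhood of $\omega$ such that $\varphi^j\sim\nu$ for every translation invariant $\varphi$ in it for which $\varphi^j$ satisfies Condition T$(\xi)$. In particular, $\omega^j\sim\nu$.
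\end{prop}

\subsection{The matrix product form}

By Proposition \ref{prop:atomic}, the object $\one$ of $\fW$ is a direct sum $\caL$ of objects of $\caM$, in the sense of Notation \ref{nota}. Thus $\fW(Y,Z)=\Hom(\caL Y,\caL Z)$. The isomorphism $g\otimes-\cong\sigma$ extends by normality to a unitary $V:g\caL\to\caL X$.

For $a:g^nE\to EZ$ and $b:g^kE\to EZ'$ we write
\[
a*b=(a\otimes1_{Z'})(1_{g^n}\otimes b):g^{n+k}E\to EZZ' .
\]
This is the concatenation of MPS tensors. With the $n$-fold product $V_n=V*\cdots*V$ we have
\begin{equation}\label{eq:sigma}
\sigma^n(a)=(V_n\otimes1_Z)(1_{g^n}\otimes a)(V_n^*\otimes1_Y),\qquad a\in\fW(Y,Z).
\end{equation}
Let $\rho$ be the density of $\omega$ on $\End(\caL)$ with respect to $\Tr$. By translation invariance, the density of $\omega$ on $\End(\caL X^n)$ is $\rho_n=V_n(1\otimes\rho)V_n^*$. Its partial trace over $X^n$ is $\rho$. In particular, the restriction of $\omega$ to $n$ consecutive sites is represented by the unit vector
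\[
\Psi_n=V_n(1_{g^n}\otimes\rho^{1/2})
\]
in the space of Hilbert--Schmidt morphisms $g^n\caL\to\caL X^n$, on which $A\in\End(X^n)$ acts by $1_\caL\otimes A$.

Let $\iota:D\to\caL$ be an isometry with $D\in\caM$, and $\lambda=\omega(\iota\iota^*)$. We truncate the tensor and bend its left leg:
\[
v_n=(\iota^*\otimes1)V_n(1\otimes\iota):g^nD\to DX^n,\qquad
\hat v_n=(\sr^*\otimes1)(1_{\bar D}\otimes v_n):\bar Dg^nD\to X^n .
\]
The next lemma takes the place of the primitivity of the transfer operator.

\begin{lem}\label{lem:gram}
There is a positive $\theta\in\End(\bar D)$ with $\Tr\theta=\lambda$ and $\|\hat v_n^*\hat v_n-\theta\otimes1_{g^nD}\|\to0$.
\end{lem}
\begin{proof}
Let $t=(1\otimes\iota)\sr\sr^*(1\otimes\iota^*)\in\End(\bar D\caL)$ and
\[
T_n=(1_{\bar D}\otimes V_n^*)(t\otimes1_{X^n})(1_{\bar D}\otimes V_n)\in\End(\bar Dg^n\caL).
\]
Then $\hat v_n^*\hat v_n=(1\otimes\iota^*)T_n(1\otimes\iota)$. We restrict $n$ to a residue class $k$ modulo the order of $g$, and identify $g^n$ with $g^k$ by a unitary. Let $T$ be a $\sigma$-weak limit point of the bounded sequence $T_n$.

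If $a\in\Hom(X^nY,X^nZ)\subset\fL(Y,Z)$, then $\sigma^n(a)$ is $1_\caL$ tensored with a morphism of $\caC$. So $1_{\bar D}\otimes\sigma^n(a)$ intertwines $t\otimes1$. By \eqref{eq:sigma}, $1_{\bar Dg^n}\otimes a$ intertwines $T_n\otimes1$. Such $a$ are $\sigma$-weakly dense, and we conclude that
\begin{equation}\label{eq:nat}
(T\otimes1_Z)(1\otimes a)=(1\otimes a)(T\otimes1_Y),\qquad a\in\Hom(\caL Y,\caL Z).
\end{equation}
Choose a simple $m\subset\caL$ and an isometry $b:\one_\caD\to\caL\bar m$. Given $E\in\caM$ and $\eta:E\to\caL$, apply \eqref{eq:nat} with $Y=\bar mE$, $Z=\one$ and $a=b^*\otimes\eta$. Composing on the right with $1\otimes b\otimes1_E$, we find
\[
T(1\otimes\eta)=\theta'\otimes\eta,\qquad\theta'=(1\otimes b^*)(T\otimes1_{\bar m})(1\otimes b)\in\End(\bar Dg^k).
\]
As $\eta$ is arbitrary and $g$ is invertible, $T=\theta\otimes1_{g^k\caL}$ for a positive $\theta\in\End(\bar D)$.

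To identify $\theta$, let $y\in\End(\bar D)$. For every $n$,
\[
\Tr\big(T_n(y\otimes1\otimes\rho)\big)=\Tr\big((t\otimes1)(y\otimes\rho_n)\big)=\Tr\big(t(y\otimes\rho)\big).
\]
Hence $\Tr(\theta y)=\Tr(t(y\otimes\rho))$. So $\theta$ depends neither on the limit point nor on $k$, and $y=1$ gives $\Tr\theta=\Tr(\iota^*\rho\iota)=\lambda$. After compression by $\iota$ the spaces are finite dimensional, so the convergence is in norm.
\end{proof}

\begin{lem}\label{lem:cut}
Let $0<\delta<1$. There are a bond $(D,\zeta)$, an isometry $\iota:D\to\caL$ and $L_0\in\bbN$ with the following properties.
\begin{enumerate}
\item Let $n\ge L_0$, let $Z$ contain $X^n$, and let $\mathsf J:\bar Dg^nD\to Z$ be an isometry. Put $v'=(1_D\otimes\mathsf J)(\zeta\otimes1_{g^nD})$. Then there is a unitary $w\in\End(Z)$ with $\|(1_D\otimes w)v_n-v'\|\le\delta$.
\item If $(n_i,v_i',w_i)$, $i=1,\dots,k$, are as in 1.\ and $n=\sum n_i$, then in the Hilbert--Schmidt norm
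\begin{equation}\label{eq:cut}
\big\|(w_1\otimes\cdots\otimes w_k)\Psi_n-(\iota\otimes1)(v_1'*\cdots*v_k')(1_{g^n}\otimes\iota^*\rho^{1/2})\big\|\le(2k+1)\delta .
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\iota$ with $\lambda>1-\delta^2$, and set $\zeta=\lambda^{-1/2}(1_D\otimes\theta^{1/2})\bar\sr$. This is an isometry because $\Tr\theta=\lambda$.

1. Let $f$ be the support of $\theta\otimes1_{g^nD}$. By Lemma \ref{lem:gram}, $\hat v_n(1-f)\to0$ and $|\hat v_nf|-\theta^{1/2}\otimes1\to0$. For large $n$, the partial isometry $u$ in the polar decomposition of $\hat v_nf$ has initial projection $f$. By semisimplicity, there is a unitary $w$ with $wu=\mathsf Jf$. Then $w\hat v_n-\mathsf J(\theta^{1/2}\otimes1)\to0$, uniformly in $Z$ and $\mathsf J$. Since $v_n=(1_D\otimes\hat v_n)(\bar\sr\otimes1)$, we get $(1\otimes w)v_n-\lambda^{1/2}v'\to0$. It remains to note that $1-\lambda^{1/2}<\delta$.

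2. Let $x_i=n_1+\cdots+n_i$, and $p_i=\sigma^{x_i}(\iota\iota^*)\otimes1\in\End(\caL X^n)$ for $0\le i\le k$. Then $\|(1-p_i)\Psi_n\|^2=1-\lambda<\delta^2$, so $\|\Psi_n-p_0\cdots p_k\Psi_n\|\le(k+1)\delta$. By \eqref{eq:sigma},
\[
p_0\cdots p_k\Psi_n=(\iota\otimes1)(v_{n_1}*\cdots*v_{n_k})(1\otimes\iota^*\rho^{1/2}).
\]
Applying $w_1\otimes\cdots\otimes w_k$ replaces each $v_{n_i}$ by $(1\otimes w_i)v_{n_i}$. All factors are contractions, so replacing them one by one by the $v_i'$ costs at most $k\delta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:red}}

Choose an integer $K\ge2$ and $\delta>0$ such that
\begin{equation}\label{eq:Kdelta}
(40K+1)^2\delta^2+40(1-e^{-1})^K<\eps_*^2 .
\end{equation}
Let $(D,\zeta)$, $\iota$ and $L_0$ be given by Lemma \ref{lem:cut}. Let $Y$ and $\xi$ be as in the proposition, and fix isometries of $X$ and $X_D$ into $Y$. For $n\ge L_0$ we apply the lemma with $Z=Y^n$ and the isometry $\mathsf J_n$ of \eqref{eq:Jn}. We get $v'_n$ and unitaries $w_n=e^{-ib_n}$, with $b_n\in\caA(Y)_{(0,n]}$ self-adjoint. From \eqref{eq:Jn} we see that $v_n'*v_m'=v_{n+m}'$. So the second vector in \eqref{eq:cut},
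\[
\Psi_n'=(\iota\otimes1)v_n'(1\otimes\iota^*\rho^{1/2}),
\]
\emph{does not depend on the partition of $n$}. It has norm at most $1$, and it is fixed by the $n-1$ model projections supported in the $n$ sites.

\emph{Step 1: the markers.} Fix $L\ge\max\{L_0,\xi,2\}$, and put $l=4KL$ and $R=l+L$. The chain $\caA(\tilde X)$ is the tensor product of $\caA(Y)$ with a chain of qubits. Since one-site unitaries preserve $\sim$ and Condition T, we may choose the isometries of $X$ and $X_D$ into $\tilde X$. We let them factor through the embedding $Y\to\tilde X$ which puts the qubit in the state
\[
\chi=\sqrt{1-1/L}\,|0\rangle+\sqrt{1/L}\,|1\rangle .
\]
In this state the qubit values $z_x\in\{0,1\}$ are independent, and $z_x=1$ has probability $1/L$.

Call $x$ a \emph{marker} if $z_x=1$ and $z_y=0$ for $x-L<y<x$. Markers are at least $L$ apart. The event that $(L,2L]$ contains a marker depends only on the $z_y$ with $y\in(0,2L]$, and it has probability $(1-1/L)^{L-1}\ge e^{-1}$. Hence an interval of length $l/2$ has no marker with probability at most $(1-e^{-1})^K$.

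\emph{Step 2: the flow.} Let $m_n$ be the diagonal projection of the qubit chain on which $0$ and $n$ are consecutive markers. Put
\[
k=\sum_{n=L}^{l}b_n\otimes m_n,\qquad\beta=e^{i\delta_k}.
\]
All translates of the terms $b_n\otimes m_n$ commute. Indeed, if two of the intervals $(x,x+n]$ meet without being equal, the product of their marker projections is zero. Each term is supported on at most $R$ sites, so $\beta^{\pm1}(\caA_I)\subset\caA_{I^{+R}}$. Consequently, if $\varphi^j$ satisfies Condition T$(\xi)$, then $\varphi^j\circ\beta$ satisfies Condition T$(3R)$. On vectors, $\beta$ applies $w_n$ to every segment between consecutive markers at a distance $n\le l$.

\emph{Step 3: the estimate.} Let $Q_{(0,3R]}$ refer to the model on $\tilde X$. We claim that
\begin{equation}\label{eq:close}
\omega^j\circ\beta(Q_{(0,3R]})<\eps_*^2 .
\end{equation}
This observable is supported in $I=[1,3R+1]$, and $3R+1\le4l-L$. Write $z=(z^{\rm in},z^{\rm out})$ for the qubit values inside and outside $I$. Let $x_-$ be the last marker $\le0$, let $x_+$ be the first marker $>4l$, and put $n=x_+-x_-$. These exist almost surely. They, and all gates outside $(x_-,x_+]$, depend only on $z^{\rm out}$. These outer gates commute with the observable and cancel. Let $U_z$ be the product of the gates inside $(x_-,x_+]$. Then
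\[
\omega^j\circ\beta(Q_{(0,3R]})=\mathbb E_{z^{\rm out}}\Big\|Q_{(0,3R]}\sum_{z^{\rm in}}\sqrt{\mathbb P(z^{\rm in})}\;U_z\Psi_n\otimes|z^{\rm in}\rangle\Big\|^2
\le\mathbb E_z\|U_z\Psi_n-\Psi_n'\|^2 ,
\]
because $Q_{(0,3R]}$ annihilates $\Psi_n'\otimes\chi^{\otimes I}$.

Except with probability at most $10(1-e^{-1})^K$, each of the ten intervals $(al/2,(a+1)l/2]$, $-1\le a\le8$, contains a marker. In that case the markers cut $(x_-,x_+]$ into at most $5l/L=20K$ segments, with lengths in $[L,l]$, and \eqref{eq:cut} gives $\|U_z\Psi_n-\Psi_n'\|\le(40K+1)\delta$. Otherwise this norm is at most $2$. So \eqref{eq:close} follows from \eqref{eq:Kdelta}.

\emph{Step 4.} The strict inequality \eqref{eq:close} persists for all $\varphi$ in a weak$^*$ neighborhood of $\omega$. If $\varphi$ is as in the proposition, Proposition \ref{prop:rigid} applies to $\varphi^j\circ\beta$ at the scale $3R$, and gives $\varphi^j\sim\nu$. By Corollary \ref{cor:enl} and Lemma \ref{lem:T}, $\varphi=\omega$ is allowed when $\xi$ is large. \qed

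\section{Paths of gapped Hamiltonians}\label{sec:path}

In this section we pass from flows to paths of finite range interactions. Let $\nu$ be a model state, with projections $P$ and $Q$. The algebra $\caA^\infty$, its norms $|\cdot|_m$ and the conditional expectations $E_r$ are defined in Appendix \ref{app}.

\begin{prop}\label{prop:path}
If $(h,\omega)$ is a gapped system with $\omega\sim\nu$, then $(h,\omega)\simeq_B(Q,\nu)$. The path can be chosen so that each Hamiltonian on it, except possibly the first, has exactly one translation invariant ground state.
\end{prop}

\begin{lem}\label{lem:rel}
There is a constant $C$ such that every self-adjoint $w\in\caA^\infty$ with $\|w\|_\nu=0$ satisfies
\[
\pm w\le C|w|_6\sum_y(1+|y|)^{-2}Q_y .
\]
\end{lem}
\begin{proof}
Let $\Pi_0=1$ and $\Pi_r=P_{[-r-1,r]}$ for $r\ge1$. By \eqref{eq:ltqo}, $\|A\Pi_r\|=\|A\|_\nu$ for $A\in\caA_{[-r,r]}$ and $r\ge1$. Approximating $w$ by such an $A$, we get $\|w\Pi_r\|\le2|w|_6(1+r)^{-6}$. For the orthogonal projections $G_r=\Pi_r-\Pi_{r+1}$ it follows that
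\[
w=\sum_{r,r'}G_rwG_{r'},\qquad\|G_rwG_{r'}\|\le2|w|_6(1+r)^{-3}(1+r')^{-3}.
\]
By the Cauchy--Schwarz inequality, $\pm w\le C|w|_6\sum_r(1+r)^{-3}G_r$. Finally, $G_r\le\sum_{|y|\le r+2}Q_y$.
\end{proof}

The point of the next lemma is that its threshold is uniform as $s\downarrow0$, although $f$ is not frustration-free and may have other ground states.

\begin{lem}\label{lem:stab}
Let $f\in\caA^\infty$ be self-adjoint. Assume that $\nu$ satisfies \eqref{eq:gap} for $f$ with $\gamma\le1/2$, and that $\nu$ minimizes $\varphi(f)$ among translation invariant states. Let $\caV$ be a bounded set of self-adjoint elements of $\caA^\infty$. Then there is $\eta>0$ with the following property. For $s\in[0,1]$ and $v\in\caV$ with $\|v\|\le\eta$, there is a translation invariant state $\nu_{s,v}$ which satisfies \eqref{eq:gap}, with the same $\gamma$, for
\[
f_{s,v}=(1-s)f+s(Q+v).
\]
It is weak$^*$ continuous in $(s,v)$, and equals $\nu$ if $sv=0$. For $s>0$ it is the only translation invariant state which minimizes $\varphi(f_{s,v})$.
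\end{lem}
\begin{proof}
\emph{Step 1: a finite perturbation.} We work in the GNS representation of $\nu$. Let $H_0$ be the GNS Hamiltonian of $f_{s,0}$, and $H_Q=\sum_yQ_y$. On the core $\caA^\infty\Omega$ we have
\begin{equation}\label{eq:H0}
H_0\ge(1-s)\gamma(1-\pO)+sH_Q,\qquad H_Q\ge1-\pO .
\end{equation}
Fix $N$, and put $V=s\sum_{|x|\le N}\tau_x(v)$ and $H(t)=H_0+tV$ for $t\in[0,1]$. Let $\mu$ be a real Schwartz function with integral $1$ whose Fourier transform is supported in $(-\gamma/2,\gamma/2)$. Define
\[
\caF_t(a)=\int\mu(u)\,e^{iuH(t)}ae^{-iuH(t)}du,\qquad
\caI_t(a)=\int\mu(u)\int_0^ue^{iu'H(t)}ae^{-iu'H(t)}du'\,du .
\]
By Lemma \ref{lem:ql} these maps preserve $\caA^\infty$, and we have $i[H(t),\caI_t(a)]=\caF_t(a)-a$. Let $U(t)\in\caA^\infty$ be the unitary solution of $U'=i\caI_t(V)U$, $U(0)=1$. Then $(U^*HU)'=U^*\caF_t(V)U$, so
\begin{equation}\label{eq:conj}
U(t)^*H(t)U(t)=H_0+s\sum_{|x|\le N}w_x(t),\qquad w_x(t)=\int_0^tU(t')^*\caF_{t'}(\tau_x(v))U(t')\,dt'.
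\end{equation}
Applying Lemma \ref{lem:ql} first to $H(t)$ and then to $U(t)$, we get $|\tau_{-x}(w_x(t))|_6\le C|v|_6$. The constant depends only on $f$, $\gamma$ and $\caV$. On the bounded set $\caV$, the norm $|v|_6$ is small when $\|v\|$ is small.

\emph{Step 2: the gap stays open.} Suppose that for $t\le t_0$ the bottom of the spectrum of $H(t)$ is a simple eigenvalue with a gap of at least $\gamma/2$. Then every $\caF_t(a)$ commutes with the ground state projection of $H(t)$. So the derivative of \eqref{eq:conj} commutes with the ground state projection of \eqref{eq:conj}. Hence this projection is constant, and equal to $\pO$. It follows that $\Omega$ is an eigenvector of each $w_x(t)$. If $\eta$ is small, Lemma \ref{lem:rel} gives
\begin{equation}\label{eq:wx}
\pm\big(w_x(t)-\nu(w_x(t))\big)\le\sum_yc_yQ_{x+y},\qquad\text{with fixed }c_y\ge0,\quad\sum_yc_y=\tfrac12 .
\end{equation}
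By \eqref{eq:H0}, \eqref{eq:conj} and \eqref{eq:wx}, the gap of $H(t)$ is then at least $(1-s)\gamma+s/2\ge\gamma$ for $t\le t_0$. Since $V$ is bounded, the gap is continuous in $t$, so we may take $t_0=1$. The choice of $\eta$ was independent of $N$ and $s$.

\emph{Step 3: the limit $N\to\infty$.} By Lemma \ref{lem:ql} and dominated convergence, $\caF_t$ and $\caI_t$ converge to the maps $\caF_t^\infty$ and $\caI_t^\infty$ defined by the dynamics of $f_{s,tv}$. Likewise, $\Ad U(t)^*$ converges to the translation invariant dynamics $\beta_t$ generated by $k(t)=-s\caI^\infty_t(v)$. Put $\nu_{s,v}=\nu\circ\beta_1$. Inequality \eqref{eq:gap} passes to the limit. The continuity in $(s,v)$ also follows from Lemma \ref{lem:ql}, and $\beta_1={\rm id}$ if $sv=0$.

\emph{Step 4: uniqueness.} A translation invariant state $\varphi$ satisfies $\varphi(\delta_a(b))=-\varphi(\delta_b(a))$. Applying this to $\varphi\circ\beta_t$, we find
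\[
\frac{d}{dt}\varphi\circ\beta_t(f_{s,tv})=s\,\varphi\circ\beta_t\big(i\delta_{f_{s,tv}}(\caI_t^\infty(v))+v\big)=s\,\varphi\circ\beta_t(\caF_t^\infty(v)).
\]
Hence $\varphi\circ\beta_1(f_{s,v})=(1-s)\varphi(f)+s\varphi(Q)+s\varphi(w)$, where $w=\lim_Nw_0(1)$. By \eqref{eq:wx}, $|\varphi(w)-\nu(w)|\le\varphi(Q)/2$. Therefore
\[
\varphi\circ\beta_1(f_{s,v})-\nu_{s,v}(f_{s,v})\ge\tfrac s2\varphi(Q),
\]
and $\varphi(Q)>0$ unless $\varphi=\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:path}]
Let $\omega=\nu\circ\alpha_1$, where $\alpha_t$ is the dynamics of a flow, and put $f=\alpha_1(h)$. By Lemma \ref{lem:energy}, $f$ satisfies the assumptions of Lemma \ref{lem:stab}, after we decrease $\gamma$ if necessary. For $r\ge1$ let
\[
q_t=E_r(\alpha_t^{-1}(Q))\in\caA_{[-r,r]},\qquad v_t=\alpha_t(q_t)-Q .
\]
These are continuous in $t$, with $q_0=Q$ and $v_0=0$. By Lemma \ref{lem:ql}, the $v_t$ lie in a bounded set $\caV$ independent of $r$, and $\sup_t\|v_t\|\to0$ as $r\to\infty$. Fix $r$ with $\sup_t\|v_t\|\le\eta$. Then
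\[
\big((1-s)h+sq_1,\ \nu_{s,v_1}\circ\alpha_1\big),\quad s:0\to1,\qquad\text{followed by}\qquad
\big(q_t,\ \nu_{1,v_t}\circ\alpha_t\big),\quad t:1\to0,
\]
is a path from $(h,\omega)$ to $(Q,\nu)$ with bounded range and gap $\gamma$. The uniqueness follows from the last statement of Lemma \ref{lem:stab} and Lemma \ref{lem:energy}.
\end{proof}

\begin{rem}\label{rem:charged}
Let $\caB\supset\caA$ be a chain which also contains charged observables. By this we mean a translation covariant net of finite dimensional algebras $\caB_I\supset\caA_I$ which commute for disjoint intervals. Suppose that all pure extensions of $\omega$ to $\caB$ satisfy \eqref{eq:gap} on $\caB^{\rm loc}$, with a common $\gamma\le1/2$. Then the same holds along the above path.

Indeed, flows act on $\caB$ and map pure extensions bijectively to pure extensions. So it suffices to repeat Steps 1--3 in the GNS representation of a pure extension of $\nu$. Only the second inequality of \eqref{eq:H0} needs a new proof. The element $w=\int\mu(u)e^{iu\delta_f}(f)du-\nu(f)$ satisfies $\delta_w=\delta_f$ and $\|w\|_\nu=0$. So Lemma \ref{lem:rel} shows that the GNS Hamiltonian of $f$ is at most $CH_Q$. Hence $\ker H_Q=\bbC\Omega$, and $H_Q$ has integer spectrum.
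\end{rem}

\section{Bulk classification}

In this section we complete the proofs of the two theorems.

\subsection{Proof of Theorem \ref{thm:ti}}

We first show that enlargement preserves the label. Let $j:X\to X'$ be an isometry. We apply Proposition \ref{prop:red} to $\omega$ and to $\omega^j$, with one $Y$ which is large enough for both, and with an isometry $j':X'\to Y\oplus Y$. By Lemma \ref{lem:model}, the state $\omega^{j'j}$ is then $\sim$-equivalent to a model state with label $\Ind(\omega)$, and to one with label $\Ind(\omega^j)$. By Lemma \ref{lem:flowinv},
\begin{equation}\label{eq:indenl}
\Ind(\omega^j)=\Ind(\omega).
\end{equation}

\emph{2.\ implies 3.} This follows from \eqref{eq:indenl} and Lemma \ref{lem:flowinv}.

\emph{1.\ implies 3.} By \eqref{eq:indenl}, it suffices to show that $\Ind(\omega_s)$ is locally constant along a path $(h_s,\omega_s)$. By Corollary \ref{cor:enl} and Lemma \ref{lem:T}, all enlargements $\omega_s^j$ satisfy Condition T$(\xi)$ with one $\xi$. Apply Proposition \ref{prop:red} to $\omega_{s_0}$. For $s$ near $s_0$ we get $\omega_s^j\sim\nu\sim\omega_{s_0}^j$, and hence $\Ind(\omega_s)=\Ind(\omega_{s_0})$.

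\emph{3.\ implies 1.\ and 2.} Represent both labels by one pair $(\caM,g)$, and let $(D_i,\zeta_i)$ be the bonds of Proposition \ref{prop:red}. Put $Y=X_0\oplus X_1\oplus X_{D_0\oplus D_1}$ and $\tilde X=Y\oplus Y$. By that proposition and Lemma \ref{lem:bonds},
\[
\omega_0^{j_0}\sim\nu_0\sim\nu_1\sim\omega_1^{j_1}.
\]
This proves 2. Proposition \ref{prop:path} connects both enlarged systems to the model system of $\nu_0$. This proves 1.\ and the statement on uniqueness.

Finally, let $(\caM,g)$ be given. Any nonzero $D\in\caM$ with $\zeta=\bar\sr/\|\bar\sr\|$ is a bond, and its model on a generating object containing $X_D$ has label $[\caM,g]$ by Lemma \ref{lem:model}. \qed

\subsection{Proof of Theorem \ref{thm:per}}

Blocking changes neither $\fL$ nor the family \eqref{eq:func}, so it does not change $\caM_\omega$. Hence the ``only if'' part follows from Theorem \ref{thm:ti}.

Since $\dim X>1$, the number of simple summands of $X^{L-r_X}$ tends to infinity. Each of them, tensored with $X^{r_X}$, contains every simple object. So any given object embeds in $X^L$ for all large $L$. Together with Lemma \ref{lem:model}, this shows that every $\caM$ occurs.

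For the ``if'' part we may assume, after blocking, that both systems are gapped systems on $X$, with labels $[\caM,g_0]$ and $[\caM,g_1]$. Let both states satisfy Condition T$(\xi)$. Apply Lemma \ref{lem:cut} to each of them with $\delta=\eps_*/5$. We obtain bonds $(D_i,\zeta_i)$ and a common $L_0$. Put $D=D_0\oplus D_1$. Choose $L\ge\max\{L_0,\xi\}$ such that $g_0^L\cong g_1^L\cong\one_\caD$ and such that there is an isometry $j:\bar DD\to X^L$.

From now on we work on the chain $\caA(X^L)$. Let $\nu_i$ be the model state of $(D_i,\zeta_i)$ for $(\caM,\one_\caD)$, defined by the restriction of $j$. We use this restriction as $\mathsf J$ in Lemma \ref{lem:cut}, with $n=L$ and $Z=X^L$. The resulting unitary acts on one site of the blocked chain. Applying it on every site, we obtain a translation invariant state $\varphi_i\sim\omega_i$, which satisfies Condition T$(1)$. For $k=2$, the second vector in \eqref{eq:cut} is fixed by the model projection, so $\|Q\|_{\varphi_i}\le5\delta=\eps_*$. Proposition \ref{prop:rigid} gives $\omega_i\sim\nu_i$, and Lemma \ref{lem:bonds} gives $\nu_0\sim\nu_1$. By Proposition \ref{prop:path}, the two $L$-blockings are bulk equivalent. \qed

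\appendix
\section{Quasi-locality estimates}\label{app}

The following estimates are standard for ordinary spin systems; see \cite{NSY1}. We recall the arguments to make clear that they use only the commutativity of the algebras of disjoint intervals. Our convention for the dynamics of a Hamiltonian $\sum_xK_x(t)$ is $\frac d{dt}\alpha_t(A)=\alpha_t(i\sum_x[K_x(t),A])$.

\begin{lem}\label{lem:LR}
Let $K_x(t)\in\caA_{(x,x+R]}$ be self-adjoint and continuous in $t$, with $R\|K_x(t)\|\le\kappa$. Let $A\in\caA_I$, and let $\alpha^{(n)}_t$ be generated by the terms with $(x,x+R]\subset I^{+nR}$. Then
\[
\|\alpha_t(A)-\alpha_t^{(n)}(A)\|\le\|A\|\sum_{m>n}\frac{(4\kappa|t|)^m}{m!},
\]
and the same holds for the inverses. If $4\kappa|t|\le1/2$, the sum is at most $(4\kappa|t|)^n$.
\end{lem}
\begin{proof}
The generators of $\alpha^{(m+1)}$ and $\alpha^{(m)}$ differ by at most $2R$ terms. For $m\ge1$ these terms commute with $\caA_{I^{+(m-1)R}}$. Let $\Delta_m(t)$ be the supremum of $\|\alpha^{(m)}(A)-\alpha^{(m-1)}(A)\|$ over evolutions of duration $t$. Duhamel's formula gives $\Delta_1(t)\le4\kappa t\|A\|$ and $\Delta_{m+1}(t)\le4\kappa\int_0^t\Delta_m$. Iterate and sum.
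\end{proof}

For $a\in\caA$ and $m\in\bbN$ let
\[
|a|_m=\|a\|+\sup_{r\ge0}(1+r)^m\dist(a,\caA_{[-r,r]}).
\]
Let $\caA^\infty$ be the Fr\'echet $*$-algebra on which all these norms are finite. On its bounded subsets, convergence in $\|\cdot\|$ implies convergence in every $|\cdot|_m$. We fix conditional expectations $E_r$ onto the finite dimensional algebras $\caA_{[-r,r]}$. They satisfy $\|a-E_r(a)\|\le2\dist(a,\caA_{[-r,r]})$ and $|E_r(a)|_m\le3|a|_m$. The formula for $\delta_a(b)$ extends continuously to $a,b\in\caA^\infty$, and so does inequality \eqref{eq:gap}.

\begin{lem}\label{lem:ql}
Let $\caV\subset\caA^\infty$ be bounded, and let $k_x(t)\in\caV$ be self-adjoint and continuous in $t$. Then $K_x(t)=\tau_x(k_x(t))$ generates a dynamics $\alpha_t$ with the following properties.
\begin{enumerate}
\item $|\alpha_t^{\pm1}(a)|_m\le C_m(1+|t|)^{4m}|a|_m$, where $C_m$ depends only on $m$ and $\caV$.
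\item If a sequence of such generators converges for each $x$ and $t$, then the corresponding $\alpha_t^{\pm1}(a)$ converge to those of the limit.
\item If we drop a part of the interaction whose terms have norms summable uniformly in $t$, then $\alpha_t$ changes by $\Ad u$. The unitary $u$ lies in the $C^*$-algebra generated by the terms.
\end{enumerate}
\end{lem}
\begin{proof}
Replace $k_x$ by $E_l(k_x)$, to which Lemma \ref{lem:LR} applies with $R=2l+1$ and $\kappa\le CR$. The commutator of the discarded part with $B\in\caA_{[-r,r]}$ is at most $C_m(1+r)l^{-m}\|B\|$ for every $m$. By Duhamel's formula the truncated dynamics converge as $l\to\infty$, and this defines $\alpha_t$.

Let $r\ge(1+|t|)^4$ and $A\in\caA_{[-r,r]}$. Take $l=\lfloor r^{1/4}\rfloor$ and $n=\lfloor r/R\rfloor$. Then $\kappa|t|=O(r^{1/2})$, while $n$ is of order $r^{3/4}$. The two estimates above give $\dist(\alpha_t^{\pm1}(A),\caA_{[-2r,2r]})\le C_mr^{-m}\|A\|$. This implies 1. Statement 2.\ follows from 1., Duhamel's formula and dominated convergence. In 3., the unitary is given by the Dyson series in the interaction picture.
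\end{proof}

A \emph{flow} is the map $\alpha_1$ for a generator $k_x(t)=k(t)$ independent of $x$, where $k:[0,1]\to\caA^\infty$ is continuous and self-adjoint. Flows commute with translations and satisfy $\alpha\circ\delta_a=\delta_{\alpha(a)}\circ\alpha$. They form a group, by reparametrization, concatenation and reversal of $k$.

\begin{thebibliography}{99}
\bibitem{BMNS} S.~Bachmann, S.~Michalakis, B.~Nachtergaele, R.~Sims, Automorphic equivalence within gapped phases of quantum lattice systems, Commun. Math. Phys. 309 (2012).
\bibitem{BBPS} L.~Bhardwaj, L.~E.~Bottini, D.~Pajer, S.~Sch\"afer-Nameki, Gapped phases with non-invertible symmetries: (1+1)d, arXiv:2310.03784.
\bibitem{BR} O.~Bratteli, D.~W.~Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, Springer, 1997.
\bibitem{BHM} S.~Bravyi, M.~B.~Hastings, S.~Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51 (2010).
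\bibitem{CGGH} S.~Carpi, T.~Gaudio, L.~Giorgetti, R.~Hillier, Haploid algebras in $C^*$-tensor categories and the Schellekens list, Commun. Math. Phys. 402 (2023).
\bibitem{CGW} X.~Chen, Z.-C.~Gu, X.-G.~Wen, Complete classification of one-dimensional gapped quantum phases in interacting spin systems, Phys. Rev. B 84 (2011), 235128.
\bibitem{DMNO} A.~Davydov, M.~M\"uger, D.~Nikshych, V.~Ostrik, The Witt group of non-degenerate braided fusion categories, J. Reine Angew. Math. 677 (2013).
\bibitem{DFC} W.~De Roeck, M.~Fraas, B.~de O.~Carvalho, Pure gapped ground states of spin chains are short-range entangled, arXiv:2511.14699.
\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, V.~Ostrik, \emph{Tensor Categories}, American Mathematical Society, 2015.
\bibitem{EJ} D.~E.~Evans, C.~Jones, An operator algebraic approach to fusion category symmetry on the lattice, arXiv:2507.05185.
\bibitem{GLM} J.~Garre-Rubio, L.~Lootens, A.~Moln\'ar, Classifying phases protected by matrix product operator symmetries using matrix product states, Quantum 7 (2023), 927.
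\bibitem{Ha} M.~B.~Hastings, An area law for one-dimensional quantum systems, J. Stat. Mech. (2007), P08024.
\bibitem{HK} M.~B.~Hastings, T.~Koma, Spectral gap and exponential decay of correlations, Commun. Math. Phys. 265 (2006).
\bibitem{In} K.~Inamura, On lattice models of gapped phases with fusion category symmetries, JHEP 03 (2022), 036.
\bibitem{IO} K.~Inamura, S.~Ohyama, 1+1d SPT phases with fusion category symmetry: interface modes and non-abelian Thouless pump, arXiv:2408.15960.
\bibitem{Jo} C.~Jones, DHR bimodules of quasi-local algebras and symmetric quantum cellular automata, Quantum Topol. 15 (2024).
\bibitem{JNPW} C.~Jones, P.~Naaijkens, D.~Penneys, D.~Wallick, Local topological order and boundary algebras, arXiv:2307.12552.
\bibitem{KSY} A.~Kapustin, N.~Sopenko, B.~Yang, A classification of invertible phases of bosonic quantum lattice systems in one dimension, J. Math. Phys. 62 (2021).
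\bibitem{KS} M.~Keane, M.~Smorodinsky, Bernoulli schemes of the same entropy are finitarily isomorphic, Ann. of Math. 109 (1979).
\bibitem{KK} A.~Kitaev, L.~Kong, Models for gapped boundaries and domain walls, Commun. Math. Phys. 313 (2012).
\bibitem{LDM} Y.~Li, M.~Dell'Acqua, A.~Mitra, Classification of Thouless pumps with non-invertible symmetries and implications for Floquet phases, arXiv:2510.01626.
\bibitem{LR} R.~Longo, J.~E.~Roberts, A theory of dimension, K-Theory 11 (1997).
\bibitem{Ma} T.~Matsui, The split property and the symmetry breaking of the quantum spin chain, Commun. Math. Phys. 218 (2001).
\bibitem{Mu} M.~M\"uger, From subfactors to categories and topology I, J. Pure Appl. Algebra 180 (2003).
\bibitem{NS} B.~Nachtergaele, R.~Sims, Lieb--Robinson bounds and the exponential clustering theorem, Commun. Math. Phys. 265 (2006).
\bibitem{NSY1} B.~Nachtergaele, R.~Sims, A.~Young, Quasi-locality bounds for quantum lattice systems I, J. Math. Phys. 60 (2019).
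\bibitem{NSY2} B.~Nachtergaele, R.~Sims, A.~Young, Stability of the bulk gap for frustration-free topologically ordered quantum lattice systems, Lett. Math. Phys. 114 (2024).
\bibitem{O3} Y.~Ogata, A class of asymmetric gapped Hamiltonians on quantum spin chains and its characterization III, Commun. Math. Phys. 352 (2017).
\bibitem{O21} Y.~Ogata, A classification of pure states on quantum spin chains satisfying the split property with on-site finite group symmetries, Trans. Amer. Math. Soc. Ser. B 8 (2021).
\bibitem{Os} V.~Ostrik, Module categories, weak Hopf algebras and modular invariants, Transform. Groups 8 (2003).
\bibitem{Re} D.~Reutter, Uniqueness of unitary structure for unitarizable fusion categories, Commun. Math. Phys. 397 (2023).
\bibitem{SPC} N.~Schuch, D.~P\'erez-Garc\'ia, J.~I.~Cirac, Classifying quantum phases using matrix product states and projected entangled pair states, Phys. Rev. B 84 (2011), 165139.
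\bibitem{TW} R.~Thorngren, Y.~Wang, Fusion category symmetry I: anomaly in-flow and gapped phases, arXiv:1912.02817.
\bibitem{VC} F.~Verstraete, J.~I.~Cirac, J.~I.~Latorre, E.~Rico, M.~M.~Wolf, Renormalization-group transformations on quantum states, Phys. Rev. Lett. 94 (2005), 140601.
\end{thebibliography}

\end{document}
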